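\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Hi{\mathcal{H}}
\def\E{\mathcal{E}}
\def\e{\varepsilon}
\def\no#1{\Vert #1\Vert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\begin{document}

\title{Unbounded Riesz transforms on Cayley graphs and co-compact coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the question whether the Riesz transform $\nabla L^{-1/2}$ is bounded on $L^p$, $2<p<\infty$, on every Cayley graph and every normal covering of a closed Riemannian manifold. This is known when the group has polynomial growth or is non-amenable. We show that the answer in general is negative. First, by twisting induced representations with a family of characters and applying $L^p$-transference, we prove that if the group is amenable and the transform is bounded for one $p>2$, then subgroups of index $N$ have first Betti number $O(N^{2/p})$. Hence it is unbounded for all $p>2$ on $\Z\wr\Z$ and on the maximal metabelian covering of a closed surface of genus at least two, for any choice of generators or metric. We then treat wreath products, and obtain examples of intermediate growth and examples which are universal coverings of closed $4$-manifolds. On $(\Z/2)\wr\Z^d$, $d\ge3$, the $L^p$-norm of $\nabla e^{-tL}$ has the exact order $t^{-1/p}$, the slowest possible. In contrast, the Riesz transform of a Cayley graph of $(\Z/2)\wr\Z$ is bounded for all $1<p<\infty$.
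\end{abstract}

\tableofcontents

\section{Introduction}

Background on Riesz transforms on non-compact spaces, with many references, is given in \cite{ACDH}. We recall here only what is needed to state our problem.

Let $\Gamma$ be an infinite, finitely generated group. By a {\em model} of $\Gamma$ we mean a space $M$ of one of the following two kinds.
\begin{itemize}
\item $M$ is a connected normal Riemannian covering of a closed manifold, with deck group $\Gamma$. Then $\nabla$ is the gradient and $L\ge0$ the Laplace--Beltrami operator.
\item $M$ is the Cayley graph of $\Gamma$ for a finite symmetric generating set $S$, with counting measure on the vertices. Then
$$\nabla f(x):=2^{-1/2}\big(f(xs)-f(x)\big)_{s\in S},\qquad Lf(x):=\sum_{s\in S}\big(f(x)-f(xs)\big).$$
\end{itemize}
In both cases the {\em Riesz transform} $\nabla L^{-1/2}$ is isometric on $L^2(M)$. We are interested in the estimate
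\begin{equation}\tag{$R_p$}
\no{\nabla L^{-1/2}f}_p\le C\no f_p,\qquad f\in L^2\cap L^p(M),
\end{equation}
and in the reverse estimate
\begin{equation}\tag{$RR_q$}
\no{L^{1/2}f}_q\le C\no{\nabla f}_q,\qquad f\in C_c^\infty(M).
\end{equation}

Strichartz \cite{Str} asked which complete manifolds satisfy $(R_p)$. It can fail for $p>2$, for instance on connected sums of Euclidean spaces \cite{CD} and on fractal-like spaces \cite{CCFR}, but these have no co-compact group of isometries. On a model of $\Gamma$, the estimate $(R_p)$ holds for all $1<p<\infty$ in two opposite situations. One is that $\Gamma$ has polynomial growth (Alexopoulos \cite{Al}, Dungey \cite{Du}). The other is that $\Gamma$ is non-amenable, so that $L$ has a spectral gap (see \cite{Br,Lo,ACDH}). For the remaining groups, the amenable ones of superpolynomial growth, the problem for $p>2$ has to our knowledge been open, and no model was known on which $(R_p)$ fails.

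For amenable Lie groups of exponential growth there are positive results, by Martini \cite{Ma} for $ax+b$ groups and by Liu and Martini \cite{LM} for Damek--Ricci spaces. The negative result closest to ours is due to Mao, Wang and Zhang \cite{MWZ}. By transference to Schr\"odinger operators, they show that for $p>2$ there is no bound which is uniform over all stratified Lie groups. On each of these groups, however, the Riesz transform is bounded.

Our method comes from the work of Ludwig, M\"uller and Souaifi \cite{LMS} on spectral multipliers of sub-Laplacians. They twist an induced representation by a holomorphic family of characters $e^{iz\nu}$, follow an eigenvector of $L$ along the family, and test an $L^p$-bounded operator on these eigenvectors. An $L^p$-transference principle allows them to pass from the group to its induced representations. We adapt this principle in Section \ref{s2}. In Section \ref{s3} we apply their scheme to the Riesz transform, at the bottom of the spectrum and for small real $z$. There the eigenvalue is governed by the $L^2$-norm of a harmonic $1$-form, and the gradient of the eigenvector by its $L^p$-norm. So $(R_p)$ forces these two norms to be comparable. Writing $b_1(\Lambda):=\dim{\rm Hom}(\Lambda,\R)$, we obtain:

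\begin{thm}\label{T1}
Let $M$ be a model of an amenable group $\Gamma$, and assume that $(R_p)$ holds on $M$ for some $2<p<\infty$.
\begin{itemize}
\item[{\bf (i)}] There is a constant $C$ such that $b_1(\Lambda)\le C\,[\Gamma:\Lambda]^{2/p}$ for every subgroup $\Lambda$ of finite index.
\item[{\bf (ii)}] If $\Lambda$ has infinite index, then every harmonic function on $M$ whose gradient is $\Lambda$-invariant and square integrable on $\Lambda\backslash M$ is constant.
\end{itemize}
\end{thm}

The group $\Z\wr\Z$ violates (i), so this already answers the question.

In Section \ref{s4} we consider wreath products $A\wr_XB:=(\bigoplus_XA)\rtimes B$, where $B$ acts on a set $X$. If $X=B$, we write $A\wr B$. Here we twist only over a sparse random subset of $X$. This also covers finite groups $A$, and it gives sharp rates.

\begin{thm}\label{T2}
Let $A\ne\{e\}$ and $B$ be finitely generated amenable groups, and let $B$ act transitively on an infinite set $X$. Assume one of the following:
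\begin{itemize}
\item[{\bf (a)}] the Schreier graph of $B$ on $X$ is transient;
\item[{\bf (b)}] $X=B$, and $B$ is not virtually cyclic;
\item[{\bf (c)}] $A$ is infinite.
\end{itemize}
Then, on every model of $A\wr_XB$, the estimate $(R_p)$ fails for all $2<p<\infty$, and $(RR_q)$ fails for all $1<q<2$. In case {\rm (a)} we have, for $2<p<\infty$,
\begin{equation}\label{sharp}
c\,t^{-1/p}\le\no{\nabla e^{-tL}}_{p\to p}\le C\,t^{-1/p},\qquad t\ge1.
\end{equation}
\end{thm}

The upper bound in \eqref{sharp} holds on any space of bounded geometry. Thus a co-compact group action does not improve it at all.

\begin{cor}
On each of the following spaces, $(R_p)$ fails for all $2<p<\infty$:
\begin{itemize}
\item[{\bf (i)}] every Cayley graph of $\Z\wr\Z$, of a non-abelian free solvable group of finite rank, or of $(\Z/2)\wr\Z^d$ with $d\ge2$;
\item[{\bf (ii)}] the maximal metabelian covering of a closed orientable surface of genus at least two, for every metric on the surface;
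\item[{\bf (iii)}] every Cayley graph of a certain group of intermediate growth;
\item[{\bf (iv)}] the universal covering of a certain closed $4$-manifold, for every metric on this manifold.
\end{itemize}
\end{cor}

Theorem \ref{T2} excludes the groups $A\wr\Z$ with $A$ finite. In Section \ref{s5} we show that it has to. Denote by $\tau$ the generator of $\Z$, and by $A_0$ the copy of $A$ at the origin.

\begin{thm}\label{T3}
Let $A\neq\{e\}$ be finite. On the Cayley graph of $A\wr\Z$ for $S=A_0\tau\cup\tau^{-1}A_0$, the estimate $(R_p)$ holds for all $1<p<\infty$.
\end{thm}

\begin{rems}${}$
\begin{itemize}
\item[{\bf (a)}] Let $A$ and $B$ be non-trivial and finitely generated, with $B$ torsion-free. By Theorems \ref{T2} and \ref{T3}, the group $A\wr B$ has a model satisfying $(R_p)$ for some $p>2$ if and only if it is non-amenable, or $A$ is finite and $B\simeq\Z$.
\item[{\bf (b)}] The groups in Theorem \ref{T3} are amenable and grow exponentially. In view of part (iii) of the Corollary, volume growth does not decide the problem for amenable groups.
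\item[{\bf (c)}] Theorems \ref{T1} and \ref{T2} apply to all models. We do not know whether Theorem \ref{T3} does.
\end{itemize}
\end{rems}

On a graph, every function counts as smooth. The letters $c,C$ denote positive constants which may depend on $M$, on the generating sets and on the exponents.

\section{Transference for induced representations}\label{s2}

\subsection{Preliminaries}

Fix a relatively compact Borel fundamental domain $D\subset M$ for $\Gamma$. Fix also a function $0\le\varphi\in C_c^\infty(M)$ with $\sum_\gamma\varphi(\gamma^{-1}x)=1$ for all $x$, which equals $1$ on a small ball $O$. On a Cayley graph we take $D=O=\{e\}$ and $\varphi=1_{\{e\}}$. There is a finite set $\Theta\subset\Gamma$, containing $e$, such that $\varphi(\gamma^{-1}\cdot)$ vanishes on the closed $1$-neighbourhood of $D$ whenever $\gamma\notin\Theta$.

The heat semigroup $e^{-tL}$ has a symmetric, $\Gamma$-invariant Markov kernel $k_t$, and
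\begin{equation}\label{kernel}
\sup_x\int_M|\nabla_xk_t(x,y)|\,dy\le C\max(1,t^{-1/2}).
\end{equation}
This is trivial on a graph. On a manifold it follows from the lower bound on the Ricci curvature (see \cite{Ba,Le}).

For $1<r<\infty$, put $G_r(t):=\no{\nabla e^{-tL}}_{r\to r}$, and let $\Psi_r(t)$ be the least constant such that
$$\no{f-e^{-tL}f}_r\le\Psi_r(t)\no{\nabla f}_r,\qquad f\in C_c^\infty(M).$$
The following facts are well known.

\begin{lemma}\label{basic}
Let $2<p<\infty$ and $1/p+1/q=1$.
\begin{itemize}
\item[{\bf (i)}] $G_p$ is non-increasing, and $G_p(t)\le C\max(t^{-1/2},t^{-1/p})$.
\item[{\bf (ii)}] $\Psi_q(t)\le\int_0^tG_p(s)\,ds$.
\item[{\bf (iii)}] $(R_p)$ implies $G_p(t)\le Ct^{-1/2}$. Each of $(R_p)$ and $(RR_q)$ implies $\Psi_q(t)\le Ct^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The semigroup is contractive, so $G_p$ is non-increasing. The bound in (i) follows by interpolation between \eqref{kernel} and $G_2(t)\le t^{-1/2}$. For (ii), use
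$$\langle f-e^{-tL}f,g\rangle=\int_0^t\langle\nabla f,\nabla e^{-sL}g\rangle\,ds.$$
The semigroup is bounded analytic on $L^r$ for $1<r<\infty$ (see \cite{St}), so that $\no{L^{1/2}e^{-tL}}_{r\to r}\le Ct^{-1/2}$. Now (iii) follows from (ii) and the identities
$$\nabla e^{-tL}=(\nabla L^{-1/2})L^{1/2}e^{-tL},\qquad f-e^{-tL}f=\int_0^tL^{1/2}e^{-sL}L^{1/2}f\,ds.$$
\end{proof}

\subsection{Representations induced over a probability space}

Let $\Gamma$ act on a standard probability space $\Omega$, preserving the measure, and let $\Hi$ be a separable Hilbert space. We say that a representation $\pi$ of $\Gamma$ is {\em induced over $\Omega$}, if it has the form
$$[\pi(\gamma)v](\omega)=\sigma(\gamma,\omega)\,v(\gamma^{-1}\omega),\qquad v:\Omega\to\Hi,$$
with unitary operators $\sigma(\gamma,\omega)$ depending measurably on $\omega$. Then $\pi$ is isometric on each of the spaces $V_r:=L^r(\Omega,\Hi)$. For a finite space $\Omega=\Gamma/\Lambda$, these are the representations $r$-induced from unitary representations of $\Lambda$, in the sense of \cite[Section 3]{LMS}. If $\Hi=\C$ and $\sigma=1$, we write $\pi=\pi_0$.

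A {\em $\pi$-section} is a smooth map $F:M\to V_r$ with $F(\gamma x)=\pi(\gamma)F(x)$. We put
$$\no F_{(r)}:=\Big(\frac1{|D|}\int_D\int_\Omega|F(x)(\omega)|^r\,d\omega\,dx\Big)^{1/r},$$
and we define $\no{\nabla F}_{(r)}$ in the same way, using the Hilbert--Schmidt norm of $\nabla F(x)(\omega)$.

A section and all its derivatives are bounded as $V_r$-valued functions. Hence $F_t(x):=e^{-tL}F(x)=\int k_t(x,y)F(y)\,dy$ is again a section. It solves the heat equation, and $e^{-tL}$ commutes with $L$. Moreover, $e^{-tL}$ is contractive for $\no\cdot_{(r)}$ by Jensen's inequality, and self-adjoint for $\no\cdot_{(2)}$. If $r\ge2$, integration by parts on $\Gamma\backslash M$ gives
$$\frac d{dt}\no{F_t}_{(2)}^2=-2\no{\nabla F_t}_{(2)}^2,\qquad \frac d{dt}\no{\nabla F_t}_{(2)}^2=-2\no{LF_t}_{(2)}^2\le0,$$
and therefore
\begin{equation}\label{energy}
2t\no{\nabla F_t}_{(2)}^2\le\no F_{(2)}^2-\no{F_t}_{(2)}^2.
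\end{equation}

\subsection{Transference of gradient estimates}

The next result is a variant of the principle of Coifman and Weiss \cite{CW}, in the form for induced representations given in \cite{An} and \cite{LMS}. We include a proof, since our operators act on $M$ and the second estimate is not an operator norm bound.

\begin{proposition}\label{transfer}
Let $\Gamma$ be amenable and $1<r<\infty$. There is a constant $c_r$, depending only on $r$, such that for every representation $\pi$ induced over a probability space, every $\pi$-section $F:M\to V_r$ and every $t>0$,
\begin{align*}
\no{\nabla e^{-tL}F}_{(r)}&\le c_r\,G_r(t)\no F_{(r)},\\
\no{F-e^{-tL}F}_{(r)}&\le c_r\,\Psi_r(t)\no{\nabla F}_{(r)}.
\end{align*}
\end{proposition}

\begin{proof}
First, both estimates hold for $f\in C_c^\infty(M,V_r)$ in place of $F$, with $L^r$-norms over $M\times\Omega$. Indeed, by density we may assume that $f\in C_c^\infty(M)\otimes V_r$ and that $\Hi$ has a finite orthonormal basis $\{e_i\}$. Apply the scalar estimates to the functions $\sum_i\pm\langle f(\cdot)(\omega),e_i\rangle$. Then average their $r$-th powers over the signs by the Khintchine--Kahane inequality, and integrate over $\omega$.

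Choose finite sets $\Phi_j\subset\Gamma$ with $|\Phi_j\gamma\,\triangle\,\Phi_j|=o(|\Phi_j|)$ for every $\gamma$, and put
$$U_j:=\Phi_jD,\qquad\chi_j:=\sum_{\gamma\in\Phi_j}\varphi(\gamma^{-1}\cdot).$$
On a tile $\gamma D$ we have $\chi_j=1_{U_j}$ and $\nabla\chi_j=0$, unless $\gamma\Theta$ meets both $\Phi_j$ and its complement. The number $n_j$ of these exceptional tiles is $o(|\Phi_j|)$. We claim that
\begin{equation}\label{cut}
\no{T(\chi_jF)-1_{U_j}TF}_r^r=o(|\Phi_j|)\quad\text{for }T\in\{{\rm Id},\nabla,e^{-tL},\nabla e^{-tL}\}.
\end{equation}
For the first two operators, the difference is uniformly bounded and supported on the exceptional tiles. For the other two, let $k$ be the modulus of the kernel of $T$. At the point $x$, the norm of the difference is at most
$$C\int_Mk(x,y)\,|\chi_j(y)-1_{U_j}(x)|\,dy,$$
which is uniformly bounded by \eqref{kernel}. The function $\kappa(\gamma):=\int_D\int_{\gamma D}k(x,y)\,dy\,dx$ is summable on $\Gamma$, and the integral over $x$ of the last expression is at most
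$$C\sum_\gamma\kappa(\gamma)\big(|\Phi_j\gamma\,\triangle\,\Phi_j|+n_j\big).$$
This is $o(|\Phi_j|)$ by dominated convergence, which proves \eqref{cut}.

Since $\no{1_{U_j}TF}_r^r=|\Phi_j|\,|D|\,\no{TF}_{(r)}^r$, and likewise for $T={\rm Id}-e^{-tL}$, the proposition follows by taking $f=\chi_jF$ and letting $j\to\infty$.
\end{proof}

\section{Harmonic forms on intermediate coverings}\label{s3}

In this section, $\Gamma$ is amenable and $(R_p)$ holds for some fixed $2<p<\infty$. Let $F$ be a section with values in $V_p$. Since $F=e^{-tL}F+\int_0^te^{-sL}LF\,ds$, Lemma \ref{basic}\,(iii) and Proposition \ref{transfer} give
$$\no{\nabla F}_{(p)}\le C\big(t^{-1/2}\no F_{(p)}+t^{1/2}\no{LF}_{(p)}\big),\qquad t>0.$$
Optimizing in $t$, we get
\begin{equation}\label{mult}
\no{\nabla F}_{(p)}^2\le C_1^2\,\no F_{(p)}\no{LF}_{(p)},
\end{equation}
where $C_1$ depends neither on $\Omega$ nor on the representation.

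\subsection{A family of twisted representations}

\begin{proposition}\label{revholder}
Assume that $\Gamma$ acts ergodically on $\Omega$. Let $h:M\to L^r(\Omega,\R)$ be smooth for every $r<\infty$, with $Lh=0$ and
\begin{equation}\label{cocycle}
h(\gamma x)=\pi_0(\gamma)h(x)+\nu(\gamma),\qquad\gamma\in\Gamma,\ x\in M,
\end{equation}
for some functions $\nu(\gamma)$ on $\Omega$. Then
$$\no{\nabla h}_{(p)}\le C_1\no{\nabla h}_{(2)}.$$
\end{proposition}

\begin{proof}
By \eqref{cocycle}, $\nu(\gamma\gamma')=\nu(\gamma)+\pi_0(\gamma)\nu(\gamma')$. So, for $z\in\R$,
$$\pi_z(\gamma):=e^{iz\nu(\gamma)}\pi_0(\gamma)$$
is a representation induced over $\Omega$, and $e^{izh}$ is a $\pi_z$-section. The function $\psi:=|\nabla h|^2$ is a $\pi_0$-section with values in every $L^r(\Omega)$, $r<\infty$. Fix $n>0$, and put
$$w:=\int_0^ne^{-sL}\psi\,ds,\qquad F_z:=e^{izh}(1-z^2w).$$
Then $Lw=\psi-e^{-nL}\psi$, and $F_z$ is a $\pi_z$-section.

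We expand at $z=0$. All remainders below are measured in $\no\cdot_{(p)}$. They are controlled by H\"older's inequality, since $\nabla h$, $w$ and the derivatives of $w$ have moments of all orders. As $Lh=0$, we have
$$L(e^{izh})=z^2e^{izh}\psi+O(|z|^3).$$
On a manifold this is the chain rule, and there is no remainder. On a graph it follows by expanding $\sum_s\big(1-e^{iz(h(xs)-h(x))}\big)$. Furthermore, $L(e^{izh}w)=e^{izh}Lw+O(|z|)$. Hence
\begin{align*}
F_z&=e^{izh}+O(z^2),\\
\nabla F_z&=iz\,e^{izh}\nabla h+O(z^2),\\
LF_z&=z^2e^{izh}\,e^{-nL}\psi+O(|z|^3).
\end{align*}
Insert this in \eqref{mult}, divide by $z^2$ and let $z\to0$. We obtain
\begin{equation}\label{pre}
\no{\nabla h}_{(p)}^2\le C_1^2\,\no{e^{-nL}\psi}_{(p)}.
\end{equation}

By the spectral theorem, $e^{-nL}\psi$ converges in $\no\cdot_{(2)}$ as $n\to\infty$. By \eqref{energy}, the limit does not depend on $x$. It is thus an invariant function on $\Omega$, hence a constant. The semigroup preserves the mean over $D\times\Omega$, so this constant is $\no{\nabla h}_{(2)}^2$. Since $e^{-nL}\psi$ is bounded in $\no\cdot_{(2p)}$, the convergence also takes place in $\no\cdot_{(p)}$. The proposition now follows from \eqref{pre}.
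\end{proof}

\begin{rem}
If $\Omega$ is finite, then $\pi_z$ is defined for all $z\in\C$, and $L$ becomes a holomorphic family of operators with compact resolvent, as in \cite{LMS}. Its lowest eigenvalue is $z^2\no{\nabla h}_{(2)}^2+O(|z|^3)$, a classical formula (compare \cite{PS}), and the eigenvector is $e^{izh}+O(z^2)$. For infinite $\Omega$ the eigenvalue $0$ need not be isolated. This is why we use $w$, an approximate corrector of the kind familiar from homogenization theory.
\end{rem}

\subsection{Proof of Theorem \ref{T1}}

Let $\Lambda$ be any subgroup of $\Gamma$, and put $Y:=\Lambda\backslash M$. Let $u$ be a real harmonic function on $M$ whose gradient is $\Lambda$-invariant and lies in $L^2(Y)$. Fix $x_0\in M$, and put
$$\tilde u(x)(\gamma\Lambda):=u(\gamma^{-1}x)-u(\gamma^{-1}x_0).$$
This is well defined, because $u(\lambda\,\cdot)-u$ is constant for $\lambda\in\Lambda$. We have
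\begin{equation}\label{unfold}
\int_D\sum_{y\in\Gamma/\Lambda}|\nabla\tilde u(x)(y)|^r\,dx=\int_Y|\nabla u|^r,\qquad 1\le r<\infty.
\end{equation}
By the case $r=2$ and interior elliptic estimates, $\tilde u$ is a smooth harmonic map from $M$ to $\ell^2(\Gamma/\Lambda)$. It satisfies
\begin{equation}\label{ucoc}
\tilde u(\gamma x)(y)=\tilde u(x)(\gamma^{-1}y)+\tilde u(\gamma x_0)(y).
\end{equation}

(i) Let $N:=[\Gamma:\Lambda]<\infty$ and $b:=b_1(\Lambda)$; we may assume $b\ge1$. By \eqref{ucoc}, Proposition \ref{revholder} applies to $\Omega=\Gamma/\Lambda$ and $h=\tilde u$. In view of \eqref{unfold}, it gives
\begin{equation}\label{RH}
\no{\nabla u}_p\le C_1\no{\nabla u}_2
\end{equation}
for the {\em normalized} measure on $Y$.

We conclude by a standard dimension count (compare \cite{Li}). By Hodge theory on the compact space $Y$, every homomorphism $\nu_0:\Lambda\to\R$ comes from a harmonic function $u$ with $u(\lambda x)=u(x)+\nu_0(\lambda)$. So there are $b$ such functions $u_i$ whose gradients are orthonormal for the normalized measure. The mean of $\sum_i|\nabla u_i|^2$ is $b$. Hence there are a point $x$ and a unit vector $\zeta$ with $\sum_i\langle\nabla u_i(x),\zeta\rangle^2\ge b/d$, where $d=\dim M$, respectively $d=|S|$. A suitable linear combination $u$ of the $u_i$ therefore satisfies
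$$\no{\nabla u}_2=1,\qquad|\nabla u(x)|^2\ge b/d.$$
A unit ball in $M$ meets a bounded number of tiles. So the interior estimate for harmonic functions on $M$, together with \eqref{RH}, yields
$$(b/d)^{p/2}\le|\nabla u(x)|^p\le C\int_Y|\nabla u|^p\le C\,N\,|D|\,C_1^p.$$
This proves (i).

(ii) Let $\Lambda$ have infinite index, and let $0<\e<1$. Take $\Omega:=\{-1,0,1\}^{\Gamma/\Lambda}$, with independent coordinates $\omega_y$ which take each of the values $\pm1$ with probability $\e/2$. The shift action of $\Gamma$ is ergodic, because $\Gamma/\Lambda$ is an infinite orbit. The map $a\mapsto\sum_y\omega_ya(y)$ is equivariant, and by Khintchine's inequality it is bounded from $\ell^2(\Gamma/\Lambda)$ to every $L^r(\Omega)$, $r<\infty$. Thus Proposition \ref{revholder} applies to
$$h(x)(\omega):=\sum_y\omega_y\,\tilde u(x)(y).$$
For vectors $a_y$ in a Euclidean space, we have $\int|\sum_y\omega_ya_y|^2d\omega=\e\sum_y|a_y|^2$. Averaging first over the signs, we also get
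$$\int_\Omega\Big|\sum_y\omega_ya_y\Big|^pd\omega\ge\int_\Omega\Big(\sum_y\omega_y^2|a_y|^2\Big)^{p/2}d\omega\ge\e\sum_y|a_y|^p.$$
By \eqref{unfold}, the proposition therefore gives
$$\e^{1/p}\no{\nabla u}_{L^p(Y)}\le C\,\e^{1/2}\no{\nabla u}_{L^2(Y)},$$
with $C$ independent of $\e$. Letting $\e\to0$, we find that $\nabla u=0$.\qed

\section{The case of wreath products}\label{s4}

In this section, $\Gamma$ is amenable, $1<q<2$ and $1/p+1/q=1$. Our aim is to bound $\Psi_q$ from below.

\subsection{Smoothing of almost invariant vectors}

Fix a finite generating set $T$ of $\Gamma$. For a representation $\pi$ induced over $\Omega$, put
$$\E(v):=\sum_{s\in T}\no{\pi(s)v-v}_2^2,\qquad v\in V_2.$$
The following lemma removes the model $M$ from the discussion. It uses the heat semigroup in the same way as Ledoux's proof of Buser's inequality \cite{Le}.

\begin{lemma}\label{smooth}
There is a constant $C$, independent of $\Omega$ and $\pi$, such that for every $t>0$ and every measurable $\xi:\Omega\to\Hi$ with $|\xi|=1$,
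$$\inf_{v\in V_2}\big(\no{\xi-v}_2^2+t\,\E(v)\big)\le C\,\Psi_q(t)\max_{s\in T}\no{\pi(s)\xi-\xi}_q.$$
\end{lemma}

\begin{proof}
Denote the maximum on the right by $\mu$. The section
$$F(x):=\sum_\gamma\varphi(\gamma^{-1}x)\,\pi(\gamma)\xi$$
satisfies $|F|\le1$, and $F=\xi$ on $O$. Near $D$ we have $F-\xi=\sum_{\gamma\in\Theta}\varphi(\gamma^{-1}\cdot)(\pi(\gamma)\xi-\xi)$. The elements of $\Theta$ are words of bounded length in $T^{\pm1}$, so $\no{\nabla F}_{(q)}\le C\mu$.

Let $F_t=e^{-tL}F$. By \eqref{energy} and Proposition \ref{transfer},
\begin{align*}
\no{F-F_t}_{(2)}^2+2t\no{\nabla F_t}_{(2)}^2&\le\no{F-F_t}_{(2)}^2+\no F_{(2)}^2-\no{F_t}_{(2)}^2\\
&=2\,{\rm Re}\langle F-F_t,F\rangle\\
&\le2\no{F-F_t}_{(q)}\le C\,\Psi_q(t)\,\mu.
\end{align*}
Let $v$ be the mean of $F_t$ over $O$. Then $\no{\xi-v}_2\le C\no{F-F_t}_{(2)}$. Moreover, $\pi(s)v$ is the mean of $F_t$ over $sO$. The Poincar\'e inequality on a fixed smooth, bounded, connected domain containing $O$ and all $sO$, $s\in T$, gives $\E(v)\le C\no{\nabla F_t}_{(2)}^2$. The lemma follows.
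\end{proof}

\subsection{Twisting over a sparse random set}

Let now $\Gamma=A\wr_XB$ be as in Theorem \ref{T2}. The construction below rests on the familiar relation between wreath products and random Schr\"odinger operators (see, e.g., \cite{LNW}).

Fix $o\in X$ and finite generating sets $T_A$ of $A$ and $T_B$ of $B$. We regard $T_A$ as a subset of the copy of $A$ at $o$, so that $T:=T_A\cup T_B$ generates $\Gamma$. Denote by $\lambda_A$ and $\lambda_X$ the natural representations of $A$ on $\ell^2(A)$ and of $B$ on $\ell^2(X)$. Put
$$\Delta_A:=\sum_{a\in T_A}(1-\lambda_A(a))^*(1-\lambda_A(a)),\qquad\Delta_X:=\sum_{s\in T_B}(1-\lambda_X(s))(1-\lambda_X(s))^*,$$
and let
$$\varrho(t):=\langle e^{-t\Delta_X}1_o,1_o\rangle$$
be the return probability of the random walk on $X$.

\begin{proposition}\label{lower}
Let $\delta>0$ belong to the spectrum of $\Delta_A$. Let $n>0$ and $0<\e<1$ satisfy $16\,\varrho(2n)\le\e$. Then
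$$\Psi_q(t)\ge c\,\delta^{-1/2}\e^{-1/q}\quad\text{for all }\ t\ge\frac1\e\Big(\frac1\delta+\int_0^n\varrho\Big),$$
where $c>0$ does not depend on $\delta,n,\e,t$.
\end{proposition}

\begin{proof}
Choose a unit vector $\eta\in\ell^2(A)$ in the spectral subspace of $\Delta_A$ for $[\delta/2,2\delta]$. Let $\Hi$ be the infinite tensor product $\bigotimes_{x\in X}\ell^2(A)$ with reference vector $\xi:=\bigotimes_x\eta$. The group $B$ permutes the factors by unitary operators $U_g$, which fix $\xi$.

Let $\Omega:=\{0,1\}^X$, with independent coordinates of mean $\e$. The group $\Gamma$ acts on $\Omega$ through $B$. We define $\pi$ as follows. For $g\in B$, put $[\pi(g)v](\omega):=U_gv(g^{-1}\omega)$. An element $a$ of the copy of $A$ at $x$ acts on $v(\omega)$ by $\lambda_A(a)$ in the factor $x$ if $\omega_x=1$, and trivially if $\omega_x=0$. This is a representation of $\Gamma$, induced over $\Omega$. The constant function $\xi$ is fixed by $B$, and so
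\begin{equation}\label{small}
\max_{s\in T}\no{\pi(s)\xi-\xi}_q=\e^{1/q}\max_{a\in T_A}\no{\lambda_A(a)\eta-\eta}\le\e^{1/q}(2\delta)^{1/2}.
\end{equation}
Put $\rho:=\int_0^n\varrho$. We shall prove that
\begin{equation}\label{claim}
\no{\xi-v}_2\le\frac14\quad\text{implies}\quad\E(v)\ge\frac{\e}{16\,(\delta^{-1}+\rho)}.
\end{equation}
Then the infimum in Lemma \ref{smooth} is at least $1/16$ for the given $t$, and the proposition follows from \eqref{small}.

Let $\no{\xi-v}_2\le1/4$, and put $w(\omega):=\langle v(\omega),\xi\rangle$. Then $|\int w|\ge3/4$ and $\no w_2\le5/4$. Since $U_g\xi=\xi$, we have
\begin{equation}\label{wB}
\sum_{s\in T_B}\no{\pi_0(s)w-w}_2^2\le\E(v).
\end{equation}
Let $Q$ be the spectral projection of $\Delta_A$ for $[\delta/2,2\delta]$, acting in the factor $o$. Then $Q\xi=\xi$. If $\omega_o=1$, it follows that
$$|w(\omega)|^2\le|Qv(\omega)|^2\le\frac2\delta\sum_{a\in T_A}\big|[\pi(a)v-v](\omega)\big|^2.$$
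By the Cauchy--Schwarz inequality,
\begin{equation}\label{wA}
\Big|\int_\Omega\omega_o\,w\,d\omega\Big|\le\big(2\e\,\E(v)/\delta\big)^{1/2}.
\end{equation}

Next, put $m:=e^{-n\Delta_X}1_o$, $f:=\int_0^ne^{-r\Delta_X}1_o\,dr$ and $\theta_s:=(1-\lambda_X(s))^*f$. Then
$$1_o=m+\Delta_Xf=m+\sum_{s\in T_B}(1-\lambda_X(s))\theta_s.$$
Since $m$ and $f$ are non-negative,
$$\no m^2=\varrho(2n)\le\frac\e{16},\qquad\sum_s\no{\theta_s}^2=\langle1_o-m,f\rangle\le f(o)=\rho.$$
The map $J:\ell^2(X)\to L^2(\Omega)$, $J\theta:=\sum_x\theta(x)(\omega_x-\e)$, is $B$-equivariant and has norm at most $\e^{1/2}$. Applying it to the decomposition of $1_o$, we get
$$\e=\omega_o-Jm-\sum_{s\in T_B}(1-\pi_0(s))J\theta_s.$$
Integrate this identity against $w$, and use \eqref{wA} and \eqref{wB}. This gives
$$\frac34\,\e\le\big(2\e\,\E(v)/\delta\big)^{1/2}+\frac5{16}\,\e+\big(\e\rho\,\E(v)\big)^{1/2}.$$
Hence $(7/16)^2\,\e\le3(\delta^{-1}+\rho)\,\E(v)$. Since $49/768>1/16$, this proves \eqref{claim}.
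\end{proof}

\subsection{Proof of Theorem \ref{T2}}

By Lemma \ref{basic}\,(iii), both $(R_p)$ and $(RR_q)$ fail as soon as $t^{-1/2}\Psi_q(t)$ is unbounded.

We use two classical estimates (see \cite[Section 14]{Wo} and \cite{VSC}). On every infinite connected graph of bounded degree, $\varrho(t)\le C(1+t)^{-1/2}$. On an infinite finitely generated group which is not virtually cyclic, and which therefore grows at least quadratically, $\varrho(t)\le C(1+t)^{-1}$. In cases (a) and (b) we fix $\delta:=\no{\Delta_A}>0$.

(a) Here $\int_0^\infty\varrho<\infty$. For large $t$, apply Proposition \ref{lower} with $\e=C/t$ and $n$ sufficiently large. We obtain
\begin{equation}\label{casea}
\Psi_q(t)\ge c\,t^{1/q},\qquad t\ge t_0.
\end{equation}

(b) Take $n$ large and $\e=C/n$. Since $\int_0^n\varrho\le C\log n$, we get $\Psi_q(t)\ge cn^{1/q}$ for $t\ge Cn\log n$. Thus $\Psi_q(t)\ge c\,(t/\log t)^{1/q}$ for large $t$.

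(c) Since $A$ is amenable, $0$ lies in the spectrum of $\Delta_A$. Since $A$ is infinite, $0$ is not an eigenvalue, hence not an isolated point of the spectrum. So $\delta$ can be chosen arbitrarily small. Take $n=\delta^{-2}$ and $\e=C\delta$. Then $\int_0^n\varrho\le C/\delta$, and
$$\Psi_q(t)\ge c\,\delta^{-1/2-1/q}\quad\text{for }t=C\delta^{-2}.$$
Thus $\Psi_q(t)\ge c\,t^{1/4+1/(2q)}$ along a sequence $t\to\infty$.

As $q<2$, the function $t^{-1/2}\Psi_q(t)$ is unbounded in all three cases.

It remains to prove \eqref{sharp}. The upper bound is Lemma \ref{basic}\,(i). For $t\ge1$ and $K\ge\max(1,t_0)$, we deduce from \eqref{casea} and Lemma \ref{basic}\,(i),\,(ii) that
$$c\,(Kt)^{1/q}\le\int_0^{Kt}G_p(s)\,ds\le C\,t^{1/q}+Kt\,G_p(t).$$
If we fix $K$ so large that $cK^{1/q}\ge2C$, we get $G_p(t)\ge(C/K)\,t^{-1/p}$.\qed

\subsection{Proof of the Corollary}

The subgroup $(\bigoplus_\Z\Z)\rtimes N\Z$ of $\Z\wr\Z$ has index $N$ and first Betti number $N+1$. Taking preimages, we see that every group which maps onto $\Z\wr\Z$ violates the conclusion of Theorem \ref{T1}\,(i), for every $p>2$. The group $\Z\wr\Z$ is metabelian and has two generators, so it is a quotient of every non-abelian free solvable group. It is also a quotient of $\Pi/\Pi''$, where $\Pi$ is the fundamental group of the surface in (ii), because $\Pi$ maps onto a free group of rank two. Together with Theorem \ref{T2}\,(b), this proves (i) and (ii).

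For (iii) and (iv) we use Theorem \ref{T2}\,(c), with $A=\Z$. If $B$ is the first Grigorchuk group and $X$ is the orbit of the ray $1^\infty$, then $\Z\wr_XB$ has intermediate growth, by Bartholdi and Erschler \cite{BE}. This gives (iii).

Finally, let $B$ be Houghton's group of those permutations of three disjoint rays which are eventually translations on each ray, and let $X$ be the union of the rays. This group is an extension of a locally finite group by $\Z^2$, hence amenable, and it is finitely presented \cite{Bn}. It acts doubly transitively on $X$, with point stabilizers isomorphic to $B$. By Cornulier \cite{Co}, a wreath product $A\wr_XB$ is finitely presented provided that $A$ and $B$ are, the point stabilizers are finitely generated, and $B$ has finitely many orbits on $X\times X$. So $\Z\wr_XB$ is finitely presented, and is therefore the fundamental group of a closed smooth $4$-manifold. This gives (iv).\qed

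\section{Lamplighter groups over the integers}\label{s5}

\subsection{Decomposition along intervals}

Let $A\neq\{e\}$ be finite, and fix $1<p<\infty$. Write $\Gamma=W\rtimes\langle\tau\rangle$, where $W=\bigoplus_{x\in\Z}A_x$ and $A_x=\tau^xA_0\tau^{-x}$. We regard a function $f$ on $\Gamma$ as a map $\Z\to\C^W$, by putting $f(x)(w):=f(w\tau^x)$.

Denote by $r_a$ the right translation by $a$ on $W$, and by $E_x$ the average of the $r_a$, $a\in A_x$. The $E_x$ are commuting conditional expectations. For the generating set of Theorem \ref{T3} we have $L=|A|\,(2-\Sigma-\Sigma^*)$, where
$$\Sigma f(x)=E_xf(x+1),\qquad\Sigma^*f(x)=E_{x-1}f(x-1).$$
For $a\in A_x$,
$$r_af(x+1)-f(x)=r_a\big[f(x+1)-E_xf(x)\big]-(1-E_x)\big[f(x)-E_xf(x+1)\big],$$
and therefore
\begin{equation}\label{grad}
\no{\nabla f}_p\le C\big(\no{(1-\Sigma)f}_p+\no{(1-\Sigma^*)f}_p\big).
\end{equation}

For a non-empty finite interval $I=\{\alpha+1,\dots,\beta-1\}$, put
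$$P_I:=(1-E_\alpha)E_{\alpha+1}\cdots E_{\beta-2}(1-E_{\beta-1}),\qquad f_I(x):=1_I(x)P_If(x).$$
Then, for $x\in I$,
\begin{equation}\label{shift}
(\Sigma f)_I(x)=f_I(x+1),\qquad(\Sigma^*f)_I(x)=f_I(x-1).
\end{equation}
On $\ell^2$, this is the decomposition used by Dicks and Schick \cite{DS}. We need it on $\ell^p$.

\begin{lemma}\label{square}
The norm $\no f_p$ is equivalent to $\big\Vert(\sum_I|f_I|^2)^{1/2}\big\Vert_p$, with equality for $p=2$.
\end{lemma}

\begin{proof}
Fix $x$. For $I\ni x$ we have $P_I=P'_\alpha P''_\beta$, where
$$P'_\alpha=(1-E_\alpha)E_{\alpha+1}\cdots E_{x-1},\qquad P''_\beta=E_x\cdots E_{\beta-2}(1-E_{\beta-1}).$$
The families $\{P'_\alpha\}_{\alpha<x}$ and $\{P''_\beta\}_{\beta>x}$ are the differences of two commuting decreasing sequences of conditional expectations. Both sequences tend strongly to $0$ on $\ell^p(W)$, since they average over larger and larger finite subgroups. So each family sums to the identity.

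For any signs $\e_\alpha,\e'_\beta$, the operator $\sum\e_\alpha\e'_\beta P'_\alpha P''_\beta$ is thus an involution, and it is a product of two martingale transforms. By Burkholder's inequality \cite{Bu}, its norm on $\ell^p(W)$ is bounded in terms of $p$ alone. Averaging over the signs by Khintchine's inequality for double sums, we find that $\no g_p$ is equivalent to $\no{(\sum_{I\ni x}|P_Ig|^2)^{1/2}}_p$ on $\ell^p(W)$, uniformly in $x$. Apply this to $g=f(x)$ and sum the $p$-th powers over $x$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

We extend functions on $I$ by zero. Let $\Delta_I$ be the Dirichlet Laplacian on $I$, given by $\Delta_Iu(x)=2u(x)-u(x+1)-u(x-1)$, and put $\partial u(x):=u(x)-u(x+1)$ for $x\in I$. Let
$$R:=(1-\Sigma)(2-\Sigma-\Sigma^*)^{-1/2},\qquad R_I:=\partial\Delta_I^{-1/2}.$$
By \eqref{shift}, $(Rf)_I=R_If_I$, where $R_I$ acts in the variable $x$ for each fixed $w\in W$. By Lemma \ref{square}, the operator $R$ is therefore bounded on $\ell^p(\Gamma)$, provided that
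\begin{equation}\label{vv}
\Big\Vert\Big(\sum_I|R_Iu_I|^2\Big)^{1/2}\Big\Vert_{\ell^p(\Z)}\le C\,\Big\Vert\Big(\sum_I|u_I|^2\Big)^{1/2}\Big\Vert_{\ell^p(\Z)}
\end{equation}
for all families of functions $u_I$ supported in $I$. The same then holds with $1-\Sigma^*$ in place of $1-\Sigma$, by reflection. So, in view of \eqref{grad}, it suffices to prove \eqref{vv}.

Put $l:=\beta-\alpha$, and extend a function $u$ on $I$ to a $2l$-periodic function which is odd about $\alpha$. On such functions, $R_I$ is given by the Fourier multiplier $(1-e^{i\theta})/|1-e^{i\theta}|=-ie^{i\theta/2}$, where $\theta=\pi k/l$ and $0<k<2l$. Summing the geometric series, we find that $R_I$ has the kernel
$$R_I(x,y)=\frac1{2l}\Big(\cot\frac{\pi(x-y+\frac12)}{2l}-\cot\frac{\pi(x+y-2\alpha+\frac12)}{2l}\Big),\qquad x,y\in I.$$
Now $\cot s-1/s$ is bounded for $|s|\le\pi/2$, and $|\cot s|\le1/s+1/(\pi-s)$ for $0<s<\pi$. Hence
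\begin{equation}\label{rem}
\Big|R_I(x,y)-\frac1{\pi(x-y+\frac12)}\Big|\le\frac C{\max(x,y)-\alpha}+\frac C{\beta-\min(x,y)}.
\end{equation}

The kernel $1/(\pi(x-y+\frac12))$ defines a discrete Hilbert transform which does not depend on $I$. It is bounded on $\ell^p(\Z)$, hence on $\ell^p(\Z,\ell^2)$. The operator with kernel $1/(\max(x,y)-\alpha)$ on $I\times I$ is dominated by $Q_I+Q_I^*$, where
$$Q_Iu(x):=\frac{1_I(x)}{x-\alpha}\sum_{\alpha<y\le x}u(y).$$
Every $Q_I$ is dominated by the Hardy--Littlewood maximal operator. By the Fefferman--Stein inequality \cite{FS}, the family $\{Q_I\}$ thus satisfies \eqref{vv} for every exponent in $]1,\infty[$. By duality, so does $\{Q_I^*\}$. The last term in \eqref{rem} is treated in the same way, after a reflection. This proves \eqref{vv}, and the theorem.\qed

\begin{thebibliography}{99}

\bibitem{Al} G.~Alexopoulos, {\em Random walks on discrete groups of polynomial volume growth}, Ann. Probab. 30 (2002).

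\bibitem{An} J.-Ph.~Anker, {\em Applications de la $p$-induction en analyse harmonique}, Comment. Math. Helv. 58 (1983).

\bibitem{ACDH} P.~Auscher, T.~Coulhon, X.~T.~Duong, S.~Hofmann, {\em Riesz transform on manifolds and heat kernel regularity}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem{Ba} D.~Bakry, {\em \'Etude des transformations de Riesz dans les vari\'et\'es riemanniennes \`a courbure de Ricci minor\'ee}, S\'eminaire de Probabilit\'es XXI, Lecture Notes in Math. 1247, Springer, 1987.

\bibitem{BE} L.~Bartholdi, A.~Erschler, {\em Growth of permutational extensions}, Invent. Math. 189 (2012).

\bibitem{Br} R.~Brooks, {\em The bottom of the spectrum of a Riemannian covering}, J. Reine Angew. Math. 357 (1985).

\bibitem{Bn} K.~S.~Brown, {\em Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987).

\bibitem{Bu} D.~L.~Burkholder, {\em Martingale transforms}, Ann. Math. Statist. 37 (1966).

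\bibitem{CCFR} L.~Chen, T.~Coulhon, J.~Feneuil, E.~Russ, {\em Riesz transform for $1\le p\le2$ without Gaussian heat kernel bound}, J. Geom. Anal. 27 (2017).

\bibitem{CW} R.~R.~Coifman, G.~Weiss, {\em Transference methods in analysis}, CBMS Regional Conf. Ser. in Math. 31, Amer. Math. Soc., 1977.

\bibitem{Co} Y.~de~Cornulier, {\em Finitely presented wreath products and double coset decompositions}, Geom. Dedicata 122 (2006).

\bibitem{CD} T.~Coulhon, X.~T.~Duong, {\em Riesz transforms for $1\le p\le2$}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem{DS} W.~Dicks, T.~Schick, {\em The spectral measure of certain elements of the complex group ring of a wreath product}, Geom. Dedicata 93 (2002).

\bibitem{Du} N.~Dungey, {\em Heat kernel estimates and Riesz transforms on some Riemannian covering manifolds}, Math. Z. 247 (2004).

\bibitem{FS} C.~Fefferman, E.~M.~Stein, {\em Some maximal inequalities}, Amer. J. Math. 93 (1971).

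\bibitem{Le} M.~Ledoux, {\em A simple analytic proof of an inequality by P.~Buser}, Proc. Amer. Math. Soc. 121 (1994).

\bibitem{LNW} F.~Lehner, M.~Neuhauser, W.~Woess, {\em On the spectrum of lamplighter groups and percolation clusters}, Math. Ann. 342 (2008).

\bibitem{Li} P.~Li, {\em On the Sobolev constant and the $p$-spectrum of a compact Riemannian manifold}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\bibitem{LM} J.~Liu, A.~Martini, {\em Riesz transforms for the distinguished Laplacian on Damek--Ricci spaces and operator-valued multivariate spectral multipliers}, arXiv:2602.02062.

\bibitem{Lo} N.~Lohou\'e, {\em Comparaison des champs de vecteurs et des puissances du laplacien sur une vari\'et\'e riemannienne \`a courbure non positive}, J. Funct. Anal. 61 (1985).

\bibitem{LMS} J.~Ludwig, D.~M\"uller, S.~Souaifi, {\em Holomorphic $L^p$-type for sub-Laplacians on connected Lie groups}, arXiv preprint, 2004.

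\bibitem{MWZ} S.-C.~Mao, Y.~Wang, Y.~Zhang, {\em A $p=2$ dichotomy for uniform Riesz transform bounds on stratified Lie groups}, arXiv:2608.20267.

\bibitem{Ma} A.~Martini, {\em Riesz transforms on $ax+b$ groups}, arXiv:2211.13924.

\bibitem{PS} R.~Phillips, P.~Sarnak, {\em Geodesics in homology classes}, Duke Math. J. 55 (1987).

\bibitem{St} E.~M.~Stein, {\em Topics in harmonic analysis related to the Littlewood--Paley theory}, Ann. of Math. Studies 63, Princeton Univ. Press, 1970.

\bibitem{Str} R.~S.~Strichartz, {\em Analysis of the Laplacian on the complete Riemannian manifold}, J. Funct. Anal. 52 (1983).

\bibitem{VSC} N.~Th.~Varopoulos, L.~Saloff-Coste, T.~Coulhon, {\em Analysis and geometry on groups}, Cambridge Univ. Press, 1992.

\bibitem{Wo} W.~Woess, {\em Random walks on infinite graphs and groups}, Cambridge Univ. Press, 2000.

\end{thebibliography}

\end{document}
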